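\documentclass[12pt,onecolumn,journal,draftclsnofoot]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,cite}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\he}{\mathrm{H}}
\newcommand{\CN}{\mathcal{N}_{\mathbb{C}}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\zeros}{\bm{0}}
\newcommand{\xs}{\bm{x}_{\mathrm{S}}}
\newcommand{\xr}{\bm{x}_{\mathrm{R}}}
\newcommand{\yr}{\bm{y}_{\mathrm{R}}}
\newcommand{\yd}{\bm{y}_{\mathrm{D}}}
\newcommand{\nr}{\bm{n}_{\mathrm{R}}}
\newcommand{\nd}{\bm{n}_{\mathrm{D}}}
\newcommand{\yri}{\bm{y}_{\mathrm{R},i}}
\newcommand{\ydi}{\bm{y}_{\mathrm{D},i}}
\newcommand{\Hsr}{\bm{H}_{\mathrm{SR}}}
\newcommand{\Hsd}{\bm{H}_{\mathrm{SD}}}
\newcommand{\Hrd}{\bm{H}_{\mathrm{RD}}}
\newcommand{\Hs}{\bm{H}_{\mathrm{S}}}
\newcommand{\Hd}{\bm{H}_{\mathrm{D}}}
\newcommand{\Hz}{\bm{H}_{0}}
\newcommand{\Gsr}{\bm{G}_{\mathrm{SR}}}
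\newcommand{\Gsd}{\bm{G}_{\mathrm{SD}}}
\newcommand{\Cv}{\bm{C}_{\mathrm{V}}}
\newcommand{\K}{\bm{K}}
\renewcommand{\S}{\bm{S}}
\newcommand{\G}{\bm{G}}
\newcommand{\F}{\bm{F}}
\newcommand{\T}{\bm{T}}
\newcommand{\Gam}{\bm{\Gamma}}
\newcommand{\Del}{\bm{\Delta}}
\newcommand{\Sig}{\bm{\Sigma}}
\newcommand{\Lam}{\bm{\Lambda}}
\newcommand{\Om}{\bm{\Omega}}
\newcommand{\setK}{\mathcal{K}}
\newcommand{\Ns}{N_{\mathrm{S}}}
\newcommand{\Nr}{N_{\mathrm{R}}}
\newcommand{\Nd}{N_{\mathrm{D}}}
\newcommand{\PS}{P_{\mathrm{S}}}
\newcommand{\PR}{P_{\mathrm{R}}}
\newcommand{\oms}{\omega_{\mathrm{S}}}
\newcommand{\omr}{\omega_{\mathrm{R}}}
\newcommand{\rdf}{R_{\mathrm{DF}}}
\newcommand{\rpdf}{R_{\mathrm{PDF}}}
\newcommand{\csb}{C_{\mathrm{CSB}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Capacity-Achieving Partial Decode-and-Forward\\ in the Gaussian MIMO Relay Channel}
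\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian inputs are known to maximize the partial decode-and-forward (PDF) rate of the Gaussian multiple-input multiple-output (MIMO) relay channel. We show that, under a condition on the dual variables of the PDF rate maximization, Gaussian PDF is optimal among all coding schemes. This determines the capacity of relay channels with independent noises for which the cut-set bound is not tight. For single antennas with positive source-to-relay, source-to-destination, and relay-to-destination signal-to-noise ratios $a$, $b$, and $c$, decode-and-forward (DF) achieves capacity if $a>b$ and $(a-b)^3(a-c)\ge a^2bc$. In particular, $a\ge\frac32(b+c)$ suffices, whereas PDF is strictly suboptimal for $a\le b+c$. For any numbers of antennas, DF achieves the capacity of almost every channel once the source-to-relay link is amplified enough. The converse combines an entropy expansion of El Gamal, Gohari, and Nair with a coupling of the two noise vectors obtained from Talagrand's transportation inequality.
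\end{abstract}

\section{Introduction}

We study the full-duplex Gaussian multiple-input multiple-output (MIMO) relay channel with fixed gains and independent noises at the relay and the destination. Our question is when a relay that only decodes and re-encodes is as good as any relay can be.

The relay channel is due to van der Meulen~\cite{Meulen}. Cover and El Gamal~\cite{CEG} established the \emph{cut-set bound} (CSB) and the \emph{decode-and-forward} (DF), \emph{partial decode-and-forward} (PDF), and compress-and-forward strategies. The classical capacity results for DF and PDF cover channels on which these strategies meet the CSB. Examples are physically degraded channels~\cite{CEG} and certain fading and MIMO channels~\cite{KGG,WZH}. For the standard single-antenna Gaussian model, the capacity has not been known for any choice of nonzero gains~\cite[Ch.~16]{EK},~\cite{JK}. A recently proposed formula for the capacity of general relay channels~\cite{Ponniah} was refuted in~\cite{Shiu}.

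For the MIMO case, Gerdes, Hellings, Weiland, and Utschick~\cite{GHWU} showed that jointly proper Gaussian inputs maximize the PDF rate. Hellings et al.~\cite{HGWU} subsequently found a convex reformulation of the rate maximization, and Jin and Kim~\cite{JK} proved that PDF is within $\min\{\Ns,\Nr\}$ bits of the CSB, where $\Ns$ and $\Nr$ count the source and relay antennas. These results leave open whether another strategy can exceed the PDF rate when the CSB is not met.

Upper bounds below the CSB were obtained for the Gaussian relay channel with a noiseless relay link by geometric arguments~\cite{WBO}, reverse hypercontractivity~\cite{LO}, and optimal transport~\cite{BWO}. For the standard model, the work closest to ours is that of El Gamal, Gohari, and Nair~\cite{EGN}, which builds on~\cite{GN}. They derived a strengthened cut-set bound, evaluated it for single antennas, and proved that it is strictly below the CSB for all nonzero gains. To our knowledge, it has not been shown to meet an achievable rate for any such gains.

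In this paper, we strengthen the optimality of Gaussian PDF from a comparison among input distributions to a comparison among all codes. We first bound the capacity of every Gaussian MIMO relay channel by a convex program that reduces to the PDF rate when one matrix variable is set to zero (Theorem~\ref{thm:upper}). The dual of the PDF problem involves a weight $\lambda$ and a noise correlation matrix $\Gam$. Our main result is that PDF achieves capacity whenever a dual solution satisfies $\lambda+\|\Gam\|^2\le1$ (Theorem~\ref{thm:main}). For single antennas, this gives the capacity in closed form on an explicit region, and it locates the transition to optimality of PDF within a factor $3/2$ in the source-to-relay gain (Theorem~\ref{thm:scalar}). For arbitrary antenna numbers, it gives the capacity of almost every channel with a sufficiently strong source-to-relay link (Theorem~\ref{thm:strong}). We do not determine the capacity for all gains, nor the exact point of the transition.

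The converse has three ingredients. The first is the entropy expansion behind~\cite[Theorem~1]{EGN}. The second is Sato's idea of optimizing over a fictitious noise correlation~\cite{Sato}. The third is Talagrand's inequality~\cite{Talagrand}, whose use in relay converses goes back at least to~\cite{BWO}. We apply it to correlate the noises even after conditioning on variables that depend on the relay noise. The resulting penalty is linear in the information that these variables carry about that noise, and this makes an exact result possible.

\emph{Notation:} Logarithms are natural. We write $\bm{A}^\he$, $|\bm{A}|$, and $\|\bm{A}\|$ for the conjugate transpose, determinant, and spectral norm, and $\succeq$ for the positive semidefinite order. The blocks of a partitioned matrix are $\bm{A}_{11},\bm{A}_{12},\bm{A}_{21},\bm{A}_{22}$. The proper complex Gaussian distribution with covariance $\bm{C}$ is $\CN(\zeros,\bm{C})$. For sequences, $\bm{y}_i^j=(\bm{y}_i,\dots,\bm{y}_j)$ and $\bm{y}^j=\bm{y}_1^j$.

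\section{System Model}

After noise whitening, the channel is
\begin{equation}
\yr=\Hsr\xs+\nr,\qquad \yd=\Hsd\xs+\Hrd\xr+\nd,
\end{equation}
with $\Hsr\in\mathbb{C}^{\Nr\times\Ns}$, $\Hsd\in\mathbb{C}^{\Nd\times\Ns}$, and $\Hrd\in\mathbb{C}^{\Nd\times\Nr}$. The noises $\nr$ and $\nd$ are $\CN(\zeros,\id)$, independent of each other and across time. In a code of length $n$, the source input is a function of a uniform message $m$, and the relay input at time $i$ is a function of $\yr^{i-1}$. The expected powers, averaged over the block, are at most $\PS>0$ and $\PR>0$. We denote the capacity by $C$ and abbreviate
\[
\Hs=\begin{bmatrix}\Hsd\\ \Hsr\end{bmatrix},\quad \Hd=[\Hsd,\Hrd],\quad \Gsr=\Hsr^\he\Hsr,\quad \Gsd=\Hsd^\he\Hsd .
\]

To any inputs $(\xs,\xr)$ we associate two matrices. The first is their joint second moment matrix $\K$. The second is the second moment matrix $\S$ of $\xs-\bm{A}\xr$, where $\bm{A}\xr$ is the best linear mean square estimate of $\xs$. By orthogonality, inputs that satisfy the power constraints yield a pair in the compact convex set
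\begin{equation}
\setK=\bigl\{(\K,\S):\ \S\succeq\zeros,\ \K\succeq\diag(\S,\zeros),\ \tr\K_{11}\le\PS,\ \tr\K_{22}\le\PR\bigr\}.
\end{equation}
For $\Gam\in\mathbb{C}^{\Nd\times\Nr}$ with $\|\Gam\|<1$, let $\Sig_{\Gam}=\left[\begin{smallmatrix}\id&\Gam\\ \Gam^\he&\id\end{smallmatrix}\right]\succ\zeros$ and
\begin{equation}
M(\K)=\log|\id+\Hd\K\Hd^\he|,\qquad
B_{\Gam}(\S)=\log\frac{|\Sig_{\Gam}+\Hs\S\Hs^\he|}{|\Sig_{\Gam}|}.
\end{equation}
The CSB is then $\csb=\max_{\setK}\min\{B_{\zeros}(\S),M(\K)\}$.

\section{Partial Decode-and-Forward (PDF)}

The PDF strategy achieves~\cite{CEG,EK}
\begin{equation}\label{eq:pdf}
\rpdf=\sup_{p(\bm{u},\xs,\xr)}\min\bigl\{I(\bm{u};\yr|\xr)+I(\xs;\yd|\bm{u},\xr),\ I(\xs,\xr;\yd)\bigr\},
\end{equation}
where the inputs satisfy the power constraints and $(\bm{u},\xs,\xr)$ is independent of the noises. The choice $\bm{u}=\xs$ gives the DF rate~\cite{WZH}
\begin{equation}\label{eq:df}
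\rdf=\max_{\setK}\min\bigl\{\log|\id+\S\Gsr|,\ M(\K)\bigr\}.
\end{equation}

We need a dual description of $\rpdf$. Define
\begin{align}
B(\S)&=\log|\id+\S\Gsr|+\max_{\zeros\preceq\Cv\preceq\S}\log\frac{|\id+\Cv\Gsd|}{|\id+\Cv\Gsr|},\\
L(\lambda,\Gam)&=\max_{\setK}\ \lambda B_{\Gam}(\S)+(1-\lambda)M(\K),\qquad \lambda\in[0,1].
\end{align}

\begin{lemma}\label{lem:G}
Let $\G\succ\zeros$ satisfy $\G\succeq\F_k^\he\F_k$ for $k=1,2$, and put $\Gam=\F_1\G^{-1}\F_2^\he$ and $\F=\left[\begin{smallmatrix}\F_1\\ \F_2\end{smallmatrix}\right]$. If $\|\Gam\|<1$, then $\F^\he\Sig_{\Gam}^{-1}\F\preceq\G$.
\end{lemma}
\begin{proof}
The matrix $\Sig_{\Gam}-\F\G^{-1}\F^\he$ is block diagonal with blocks $\id-\F_k\G^{-1}\F_k^\he\succeq\zeros$. Hence $\left[\begin{smallmatrix}\Sig_{\Gam}&\F\\ \F^\he&\G\end{smallmatrix}\right]\succeq\zeros$, and so is its other Schur complement.
\end{proof}

The next statement collects known ideas. Its first assertion is the theorem of~\cite{GHWU}. The formula for $B(\S)$ is the sum-rate duality for the MIMO broadcast channel~\cite{Sato,VJG}, and the eigenvalue construction in the proof is from~\cite{BLPS,HGWU}. We give a short proof that includes singular $\S$.

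\begin{proposition}\label{prop:dual}
Jointly proper Gaussian inputs attain $\rpdf$. Moreover, $B(\S)=\inf_{\|\Gam\|<1}B_{\Gam}(\S)$ and
\begin{equation}\label{eq:dual}
\rpdf=\max_{\setK}\min\{B(\S),M(\K)\}=\inf_{\lambda\in[0,1],\ \|\Gam\|<1}L(\lambda,\Gam).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Achievability:} Let $(\bm{z},\xr)$, $\bm{q}$, and $\bm{v}$ be independent proper Gaussian vectors with covariances $\K-\diag(\S,\zeros)$, $\S-\Cv$, and $\Cv$. Put $\bm{u}=\bm{z}+\bm{q}$ and $\xs=\bm{u}+\bm{v}$. For the best $\Cv$, the first term in~\eqref{eq:pdf} is at least $B(\S)$, and the second equals $M(\K)$.

\emph{Converse:} The first term in~\eqref{eq:pdf} does not change if the noises are made jointly Gaussian with $\E[\nd\nr^\he]=\Gam$. It is therefore at most $I(\xs;\yr,\yd|\xr)\le B_{\Gam}(\S)$, where $\S$ is associated with the inputs. The second term is at most $M(\K)$. Applied to the inputs above with $\K=\diag(\S,\zeros)$, this also gives $B(\S)\le B_{\Gam}(\S)$.

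For the reverse inequality, let $\F_1=\Hsd\S^{1/2}$ and $\F_2=\Hsr\S^{1/2}$. Choose an invertible $\T$ with
\[
\T^\he(\id+\F_2^\he\F_2)\T=\id,\qquad \T^\he(\id+\F_1^\he\F_1)\T=\diag(\nu_j),
\]
and define $\G_0$ by $\T^\he(\id+\G_0)\T=\diag(\max\{1,\nu_j\})$. Let $\T_+$ consist of the columns of $\T$ with $\nu_j>1$, let $\bm{\Pi}$ be the orthogonal projector onto their span, and take $\Cv=\S^{1/2}\bm{\Pi}\S^{1/2}$. Since
\[
|\id+\F_k\bm{\Pi}\F_k^\he|=|\T_+^\he(\id+\F_k^\he\F_k)\T_+|\,/\,|\T_+^\he\T_+|,
\]
we get $B(\S)\ge\log|\id+\G_0|$. For $\varepsilon>0$, the matrix $\G=\G_0+\varepsilon\id$ satisfies $\G\succ\F_k^\he\F_k$. Lemma~\ref{lem:G} thus gives a $\Gam$ with $\|\Gam\|<1$ and $B_{\Gam}(\S)\le\log|\id+\G|$. Letting $\varepsilon\to0$ proves $B=\inf_{\Gam}B_{\Gam}$ and the first equality in~\eqref{eq:dual}.

Finally, $B_{\Gam}(\S)$ is concave in $\S$ and convex in $\Gam$~\cite{DC}, so $B$ is concave and upper semicontinuous. The minimax theorem~\cite{Sion}, applied first to $\lambda$ and then to $\Gam$, gives the second equality.
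\end{proof}

\section{Optimality of PDF Among All Codes}

We begin with an upper bound that holds for every channel. For an $\Nr\times\Nr$ matrix $\Del$ with $\zeros\preceq\Del\preceq\id$, let
\begin{equation}
B_{\Gam}(\S,\Del)=\log\frac{|\Sig_{\Gam(\id-\Del)}+\Hs\S\Hs^\he|}{|\Sig_{\Gam}|}.
\end{equation}
This function is jointly concave in $(\S,\Del)$, and $B_{\Gam}(\S,\zeros)=B_{\Gam}(\S)$.

\begin{theorem}\label{thm:upper}
The capacity of the Gaussian MIMO relay channel satisfies
\begin{equation}\label{eq:upper}
C\le\max_{(\K,\S)\in\setK,\ \zeros\preceq\Del\preceq\id}\ \min\Bigl\{\inf_{\|\Gam\|<1}B_{\Gam}(\S,\Del),\ M(\K)-2\tr\Del\Bigr\}.
\end{equation}
\end{theorem}

The choice $\Gam=\zeros$ shows that this bound never exceeds the CSB. By Proposition~\ref{prop:dual}, its restriction to $\Del=\zeros$ is exactly $\rpdf$.

\begin{proof}
We use Talagrand's inequality~\cite{Talagrand} in the following normalization. Every distribution $\mu$ on $\mathbb{C}^N$ has a coupling of $\bm{n}\sim\mu$ and $\bm{w}\sim\CN(\zeros,\id)$ with
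\begin{equation}\label{eq:talagrand}
\E\|\bm{n}-\bm{w}\|^2\le D\bigl(\mu\,\|\,\CN(\zeros,\id)\bigr).
\end{equation}
The coupling can be chosen to depend measurably on $\mu$~\cite[Corollary~5.22]{Villani}.

\emph{Entropy expansion:} Fix a code of length $n$, and let $(\K_i,\S_i)$ be associated with its inputs at time $i$. As in~\cite{EGN}, put
\[
\bm{t}_i=(\yr^{i-1},\bm{y}_{\mathrm{D},i+1}^n),\qquad
\delta_i=I(\bm{n}_{\mathrm{R},i};m,\bm{t}_i)=h(\nr)-h(\yri|m,\bm{t}_i).
\]
Both inputs at time $i$ are functions of $(m,\bm{t}_i)$, and $\bm{n}_{\mathrm{D},i}$ is independent of $(m,\bm{t}_i)$. Telescoping the finite entropies $h(\yr^{i-1},\bm{y}_{\mathrm{D},i}^n)$, $i=1,\dots,n+1$, gives
\begin{equation}\label{eq:tele}
h(\yd^n)-h(\yr^n)=\sum_i\bigl[h(\ydi|\bm{t}_i)-h(\yri|\bm{t}_i)\bigr].
\end{equation}
The same identity conditioned on $m$ gives $h(\yd^n|m)=nh(\nd)+\sum_i\delta_i$. In particular, every $\delta_i$ is finite, and
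\begin{equation}\label{eq:mac}
I(m;\yd^n)=h(\yd^n)-nh(\nd)-\sum_i\delta_i\le\sum_i\bigl[M(\K_i)-\delta_i\bigr].
\end{equation}
Substituting~\eqref{eq:tele} into the equality in~\eqref{eq:mac}, we also have $I(m;\yd^n)=\sum_i s_i$ with
\begin{equation}\label{eq:si}
s_i=h(\yri|\yr^{i-1})+h(\ydi|\bm{t}_i)-h(\yri|\bm{t}_i)-h(\nd)-\delta_i .
\end{equation}

\emph{Coupling:} Fix $i$ and omit it from the random vectors. The average divergence of the conditional law of $\nr$ given $(m,\bm{t})$ from $\CN(\zeros,\id)$ is $\delta_i$. Applying~\eqref{eq:talagrand} conditionally, we obtain a vector $\bm{w}\sim\CN(\zeros,\id)$ that is independent of $(m,\bm{t})$ and satisfies $\E\|\nr-\bm{w}\|^2\le\delta_i$.

Let $\E[\bm{w}\nr^\he]=\bm{U}\bm{P}$ be a polar decomposition, with $\bm{U}$ unitary and $\bm{P}\succeq\zeros$. Replacing $\bm{w}$ by $\bm{U}^\he\bm{w}$ preserves its distribution and independence, and it does not increase the mean square distance. The Cauchy--Schwarz inequality gives $\bm{P}\preceq\id$. With $\Del_i=\id-\bm{P}$, we may thus assume
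\begin{equation}\label{eq:Delta}
\E[\bm{w}\nr^\he]=\id-\Del_i,\qquad \zeros\preceq\Del_i\preceq\id,\qquad 2\tr\Del_i=\E\|\nr-\bm{w}\|^2\le\delta_i .
\end{equation}

Now take any $\Gam$ with $\|\Gam\|<1$. Let $\bm{w}'\sim\CN(\zeros,\id)$ be independent of everything else, and put
\[
\bm{n}'=\Gam\bm{w}+(\id-\Gam\Gam^\he)^{1/2}\bm{w}',\qquad \bm{y}'=\Hsd\xs+\bm{n}'.
\]
Like $\nd$, the vector $\bm{n}'$ is $\CN(\zeros,\id)$ and independent of $(m,\bm{t})$. Since $\xr$ is a function of $\bm{t}$, it follows that $h(\yd|\bm{t})=h(\bm{y}'|\bm{t})$. Hence
\begin{align}
h(\yd|\bm{t})-h(\yr|\bm{t})&=h(\bm{y}'|\yr,\bm{t})-h(\yr|\bm{y}',\bm{t})\notag\\
&\le h(\bm{y}'|\yr,\xr)-h(\nr|\bm{n}',m,\bm{t}).\label{eq:step1}
\end{align}
By data processing, $I(\nr;\bm{n}'|m,\bm{t})\le I(\bm{w};\bm{n}')=-\log|\Sig_{\Gam}|$, so that
\begin{equation}\label{eq:step2}
h(\nr|\bm{n}',m,\bm{t})\ge h(\nr)-\delta_i+\log|\Sig_{\Gam}|.
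\end{equation}
The first term of~\eqref{eq:si} is at most $h(\yr|\xr)$. When we insert~\eqref{eq:step1} and~\eqref{eq:step2} into~\eqref{eq:si}, the terms $\delta_i$ cancel and leave
\[
s_i\le h(\bm{y}',\yr|\xr)-h(\nd)-h(\nr)-\log|\Sig_{\Gam}|.
\]
Each of $\bm{n}'$ and $\nr$ is independent of $(\xs,\xr)$, and $\E[\bm{n}'\nr^\he]=\Gam(\id-\Del_i)$. After subtracting $\Hs\bm{A}\xr$, the stacked vector $(\bm{y}',\yr)$ therefore has second moment matrix $\Sig_{\Gam(\id-\Del_i)}+\Hs\S_i\Hs^\he$. The Gaussian maximum entropy bound yields $s_i\le B_{\Gam}(\S_i,\Del_i)$.

\emph{Averaging:} The matrices $\K_i,\S_i,\Del_i$ do not depend on $\Gam$. Their time averages satisfy $(\K,\S)\in\setK$ and $\zeros\preceq\Del\preceq\id$. By~\eqref{eq:mac}, \eqref{eq:Delta}, and concavity,
\[
\tfrac1nI(m;\yd^n)\le\min\{B_{\Gam}(\S,\Del),\ M(\K)-2\tr\Del\}
\]
for every $\Gam$. Fano's inequality completes the proof.
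\end{proof}

The main result identifies when $\Del=\zeros$ is optimal in~\eqref{eq:upper}.

\begin{theorem}\label{thm:main}
Suppose that the infimum in~\eqref{eq:dual} is attained at a pair $(\lambda,\Gam)$ with
\begin{equation}\label{eq:criterion}
\lambda+\|\Gam\|^2\le1 .
\end{equation}
Then $C=\rpdf$, and the capacity is achieved by PDF with jointly proper complex Gaussian inputs.
\end{theorem}
\begin{proof}
\emph{Achievability:} This is contained in Proposition~\ref{prop:dual}.

\emph{Converse:} If $\lambda=0$, then $\rpdf=\max_{\setK}M(\K)\ge C$. So let $\lambda>0$, and let $(\K^\star,\S^\star)$ attain the maximum in~\eqref{eq:dual}. Then
\begin{align*}
\rpdf&\le\lambda B(\S^\star)+(1-\lambda)M(\K^\star)\\
&\le\lambda B_{\Gam}(\S^\star)+(1-\lambda)M(\K^\star)\le L(\lambda,\Gam)=\rpdf .
\end{align*}
Equality holds throughout. Thus $(\K^\star,\S^\star)$ attains the maximum that defines $L(\lambda,\Gam)$, and $\Gam$ minimizes $B_{\Gam}(\S^\star)$ over the open unit ball. With $\bm{\Psi}=\Sig_{\Gam}+\Hs\S^\star\Hs^\he$, the vanishing of the derivative in $\Gam$ reads
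\begin{equation}\label{eq:stationary}
(\bm{\Psi}^{-1})_{21}=(\Sig_{\Gam}^{-1})_{21}=-(\id-\Gam^\he\Gam)^{-1}\Gam^\he .
\end{equation}

We bound the log-determinant in $B_{\Gam}(\S,\Del)$ by its tangent at $\bm{\Psi}$. The matrix $\Del$ enters only through the off-diagonal block $-\Gam\Del$ and its conjugate transpose, so~\eqref{eq:stationary} gives
\[
B_{\Gam}(\S,\Del)\le B_{\Gam}(\S^\star)+\tr\bigl(\nabla B_{\Gam}(\S^\star)(\S-\S^\star)\bigr)
+2\tr\bigl((\id-\Gam^\he\Gam)^{-1}\Gam^\he\Gam\Del\bigr).
\]
By~\eqref{eq:criterion}, $(\id-\Gam^\he\Gam)^{-1}\Gam^\he\Gam\preceq\frac{1-\lambda}{\lambda}\id$. The last term is therefore at most $2\frac{1-\lambda}{\lambda}\tr\Del$. Bounding $M$ by its tangent at $\K^\star$ as well, we find that
\begin{multline*}
\lambda B_{\Gam}(\S,\Del)+(1-\lambda)\bigl(M(\K)-2\tr\Del\bigr)\\
\le\rpdf+\lambda\tr\bigl(\nabla B_{\Gam}(\S^\star)(\S-\S^\star)\bigr)+(1-\lambda)\tr\bigl(\nabla M(\K^\star)(\K-\K^\star)\bigr).
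\end{multline*}
For $(\K,\S)\in\setK$, the sum of the last two terms is nonpositive, by first-order optimality of $(\K^\star,\S^\star)$ over the convex set $\setK$. The left side is at least the minimum in~\eqref{eq:upper}. Hence $C\le\rpdf$.
\end{proof}

For DF, the criterion can be verified without finding $\Gam$.

\begin{corollary}\label{cor:df}
Let $\lambda\in(0,1]$ and $\G\succ\zeros$ satisfy $\G\succeq\Gsr$ and $(1-\lambda)\G\succeq\Gsd$. If
\begin{equation}\label{eq:dftest}
\lambda\log|\id+\S\G|+(1-\lambda)M(\K)\le\rdf\qquad\text{for all }(\K,\S)\in\setK,
\end{equation}
then $C=\rdf$.
\end{corollary}
\begin{proof}
The matrix $\Gam=\Hsd\G^{-1}\Hsr^\he$ has $\|\Gam\|^2\le\|\Hsd\G^{-1/2}\|^2\|\Hsr\G^{-1/2}\|^2\le1-\lambda$. Lemma~\ref{lem:G} gives $B_{\Gam}(\S)\le\log|\id+\S\G|$. Thus $\rpdf\le L(\lambda,\Gam)\le\rdf\le\rpdf$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Single-Antenna Gaussian Relay Channel}

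Let $\Ns=\Nr=\Nd=1$, and assume that the signal-to-noise ratios
\[
a=|H_{\mathrm{SR}}|^2\PS,\qquad b=|H_{\mathrm{SD}}|^2\PS,\qquad c=|H_{\mathrm{RD}}|^2\PR
\]
are positive. For such channels, $C<\csb$ by~\cite[Theorem~2]{EGN}.

\begin{theorem}\label{thm:scalar}
\begin{enumerate}
\item If $a>b$ and
\begin{equation}\label{eq:region}
(a-b)^3(a-c)\ge a^2bc,
\end{equation}
then DF achieves capacity, and
\begin{equation}\label{eq:capacity}
C=\log\Biggl(1+\frac{\bigl(\sqrt{b(a-c)}+\sqrt{c(a-b)}\bigr)^2}{a}\Biggr).
\end{equation}
These conditions hold whenever $a\ge\frac32(b+c)$.
\item If $a\le b+c$, then $C>\rpdf$.
\end{enumerate}
\end{theorem}
\begin{proof}
By scaling and phase rotation, we may take $\PS=\PR=1$ and real positive gains.

\emph{Part 1, achievability:} The hypotheses give $a>c$ and $(a-b)(a-c)>bc$. Therefore
\[
\rho=\bigl(\sqrt{(a-b)(a-c)}-\sqrt{bc}\bigr)/a
\]
is positive. It solves $a(1-\rho^2)=b+c+2\rho\sqrt{bc}$, so $\rho<1$. For unit-power inputs with correlation $\rho$, both terms in~\eqref{eq:df} equal $\log(1+a(1-\rho^2))$, which is the right side of~\eqref{eq:capacity}.

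\emph{Part 1, converse:} For $(\K,S)\in\setK$ and $r=|K_{12}|$, we have $S\le1-r^2$. With $G=a$, the left side of~\eqref{eq:dftest} is thus at most
\[
f(r)=\lambda\log\bigl(1+a(1-r^2)\bigr)+(1-\lambda)\log\bigl(1+b+c+2r\sqrt{bc}\bigr).
\]
This function is concave on $[0,1]$. It is stationary at $\rho$ if $\lambda a\rho=(1-\lambda)\sqrt{bc}$, that is, for
\[
\lambda=\sqrt{\frac{bc}{(a-b)(a-c)}}\in(0,1).
\]
Then $f(r)\le f(\rho)\le\rdf$, which proves~\eqref{eq:dftest} and also $\rdf=f(\rho)$. The remaining condition $(1-\lambda)a\ge b$ of Corollary~\ref{cor:df} is equivalent to~\eqref{eq:region}.

Now suppose $a\ge\frac32(b+c)$, and put $x=1-b/a\in(\frac13,1)$. Then $c/a\le x-\frac13$, so~\eqref{eq:region} follows if $x^3(4-3x)\ge(1-x)(3x-1)$. Since $x(4-3x)=1+(1-x)(3x-1)\ge1$, the left side is at least $x^2$. Finally, $x^2-(1-x)(3x-1)=(2x-1)^2\ge0$.

\emph{Part 2:} Here $B(S)=\log(1+\max\{a,b\}S)$, so $\rpdf\le\log(1+\max\{a,b\})$. To exceed this rate, we use the mixed strategy of~\cite[Theorem~7]{CEG}. It achieves $\min\{R_1,R_2\}$ with
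\begin{align*}
R_1&=I(U;y_{\mathrm R}|x_{\mathrm R},V)+I(x_{\mathrm S};y_{\mathrm D},\hat y|x_{\mathrm R},U),\\
R_2&=I(x_{\mathrm S},x_{\mathrm R};y_{\mathrm D})-I(\hat y;y_{\mathrm R}|x_{\mathrm S},x_{\mathrm R},U,y_{\mathrm D})
\end{align*}
for every distribution $p(v)p(u|v)p(x_{\mathrm S}|u)p(x_{\mathrm R}|v)p(\hat y|x_{\mathrm R},y_{\mathrm R},u)$ that meets the power constraints and
\begin{equation}\label{eq:wz}
I(\hat y;y_{\mathrm R}|y_{\mathrm D},x_{\mathrm R},U)\le I(x_{\mathrm R};y_{\mathrm D}|V).
\end{equation}

Let $z_0,z_1,z_2\sim\CN(0,1)$ and $Q\sim\mathrm{Bernoulli}(\varepsilon)$ be independent. For $\eta\in[0,1]$, put
\[
V=(Q,z_0),\qquad x_{\mathrm R}=(z_0+z_1)/\sqrt2,\qquad x_{\mathrm S}=\eta z_0+\sqrt{1-\eta^2}\,z_2 .
\]
If $Q=0$, let $U=(V,z_2)$ and let $\hat y$ be constant. If $Q=1$, let $U=V$ and let $\hat y$ be $y_{\mathrm R}$ plus independent $\CN(0,\sigma^2)$ noise. Then
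\begin{align*}
R_1&=(1-\varepsilon)\log\bigl(1+a(1-\eta^2)\bigr)+\varepsilon\log\Bigl(1+\Bigl(b+\frac{a}{1+\sigma^2}\Bigr)(1-\eta^2)\Bigr),\\
R_2&=\log\bigl(1+b+c+\eta\sqrt{2bc}\bigr)-\varepsilon\log(1+\sigma^{-2}).
\end{align*}
The constraint~\eqref{eq:wz} holds if $\varepsilon\log\bigl(1+\frac{1+a}{\sigma^2}\bigr)\le\log\bigl(1+\frac{c}{2+2b}\bigr)$.

If $a\le b$, take $\varepsilon=1$, $\eta=0$, and $\sigma$ large. Then~\eqref{eq:wz} holds and both rates exceed $\log(1+b)$. If $b<a\le b+c$, fix $\sigma$ with $b+a/(1+\sigma^2)>a$ and take $\eta=\varepsilon^{2/3}$. For some $\kappa_1,\kappa_2>0$ and $\varepsilon\to0$,
\[
R_1=\log(1+a)+\kappa_1\varepsilon+O(\varepsilon^{4/3}),\qquad
R_2\ge\log(1+a)+\kappa_2\varepsilon^{2/3}-O(\varepsilon).
\]
For small $\varepsilon$, both rates exceed $\log(1+a)$ and~\eqref{eq:wz} holds.
\end{proof}

Both conditions in Theorem~\ref{thm:scalar} depend only on the ratios $a:b:c$. For example, take equal powers and path loss exponent two, and place the relay at a fraction $d$ of the way from the source to the destination. Then~\eqref{eq:region} becomes $(1-d^2)^3(1-2d)\ge d^4$. At every power level, DF achieves capacity for $d\le0.45$, and PDF does not for $d\ge0.47$.

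\section{General Gaussian MIMO Relay Channel}

We now show that the same phenomenon occurs for all antenna configurations. The matrix $\G$ in Corollary~\ref{cor:df} is obtained by channel enhancement, a technique that originates in~\cite{WSS} and was applied to the relay channel in~\cite{GHWU}.

\begin{theorem}\label{thm:strong}
Fix $\Ns,\Nr,\Nd,\PS,\PR$, and let $\Hsr=t\Hz$ with $\Hz\ne\zeros$. Then $C=\rdf$ for all sufficiently large $t$ in each of the following cases:
\begin{enumerate}
\item $\Hz$ has full column rank;
\item $\Hrd$ has full row rank;
\item $(\Hsd,\Hrd)$ lies outside a Lebesgue null set, and $\Hz$ lies outside a null set that depends on this pair.
\end{enumerate}
\end{theorem}
\begin{proof}
If $\Hsd=\zeros$, then $\rdf=\csb$. Assume therefore that $\Hsd\ne\zeros$, and put $M^\circ=\max_{\setK}M(\K)\ge C$. Suppose that $C>\rdf$ along a sequence $t\to\infty$.

\emph{Enhancement:} For each such $t$, let $(\K,\S)$ solve the convex program~\eqref{eq:df}, and put $\Om=\id+\Hd\K\Hd^\he$. Slater's condition holds, so there are multipliers $\lambda\in[0,1]$ and $\oms,\omr\ge0$ with the following properties. With $\bm{D}=\diag(\oms\id,\omr\id)$,
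\begin{align}
\Lam&:=\bm{D}-(1-\lambda)\Hd^\he\Om^{-1}\Hd\succeq\zeros, & \Lam\bigl(\K-\diag(\S,\zeros)\bigr)&=\zeros,\label{eq:kkt1}\\
\bm{\Phi}&:=\Lam_{11}-\lambda(\id+\Gsr\S)^{-1}\Gsr\succeq\zeros, & \bm{\Phi}\S&=\zeros,\label{eq:kkt2}
\end{align}
and $\tr(\bm{D}\K)=\oms\PS+\omr\PR$. Moreover, $(\K,\S)$ maximizes $\lambda\log|\id+\S\Gsr|+(1-\lambda)M(\K)$ over $\setK$, and the maximum is $\rdf$.

We have $\lambda>0$, since otherwise $\rdf=M^\circ\ge C$. Evaluating the weighted sum for a source that beamforms to a silent relay gives $\lambda\log(1+t^2\|\Hz\|^2\PS)\le M^\circ$. Hence $\lambda\to0$.

Let $\G=\Gsr+\bm{\Phi}/\lambda$. From $\bm{\Phi}\S=\S\bm{\Phi}=\zeros$ we obtain
\[
\G\S=\Gsr\S,\qquad \lambda(\id+\G\S)^{-1}\G=\Lam_{11}.
\]
Thus $(\K,\S)$ satisfies the optimality conditions for the concave left side of~\eqref{eq:dftest}, and the value there is still $\rdf$. This proves~\eqref{eq:dftest}. Furthermore, $\G\succeq\Gsr$ and $\G\succeq(\id+\G\S)^{-1}\G=\Lam_{11}/\lambda$, so
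\begin{equation}\label{eq:Glarge}
\G\succeq\tfrac12\min\{1/\lambda,t^2\}\,\bigl(\Lam_{11}+\Hz^\he\Hz\bigr).
\end{equation}

\emph{Limit:} By~\eqref{eq:kkt1} and~\eqref{eq:kkt2}, $\tr(\Lam\K)=\tr(\Lam_{11}\S)\le\lambda\Ns$. Hence $\oms\PS+\omr\PR\le\lambda\Ns+\Nd$, and the multipliers are bounded. Along a subsequence, $\K,\Om,\bm{D},\Lam$ converge to limits, which we mark by a subscript $\circ$. They satisfy
\begin{equation}\label{eq:limit}
\Lam_\circ=\bm{D}_\circ-\Hd^\he\Om_\circ^{-1}\Hd\succeq\zeros,\qquad\Lam_\circ\K_\circ=\zeros,
\end{equation}
together with complementary slackness for the power constraints. Therefore $\K_\circ$ maximizes $M$.

Let $\mathcal{V}$ be the kernel of $(\Lam_\circ)_{11}$. It suffices to show that $\Hz$ is injective on $\mathcal{V}$. Indeed, \eqref{eq:Glarge} then implies that the smallest eigenvalue of $\G$ tends to infinity. Eventually $(1-\lambda)\G\succeq\Gsd$, and Corollary~\ref{cor:df} contradicts $C>\rdf$. In case~1 there is nothing left to prove.

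Suppose $\mathcal{V}\ne\{\zeros\}$. Then the limit $\omega$ of $\oms$ is the largest eigenvalue of $\Hsd^\he\Om_\circ^{-1}\Hsd$, so $\omega>0$, and $\mathcal{V}$ is the corresponding eigenspace. For $\bm{e}\in\mathcal{V}$, let $\bar{\bm{e}}=\left[\begin{smallmatrix}\bm{e}\\ \zeros\end{smallmatrix}\right]$. Since $\Lam_\circ\succeq\zeros$, we have $\Lam_\circ\bar{\bm{e}}=\zeros$, that is,
\begin{equation}\label{eq:eig}
\Hd^\he\Om_\circ^{-1}\Hd\bar{\bm{e}}=\omega\bar{\bm{e}}.
\end{equation}
The second block of this equation is $\Hrd^\he\Om_\circ^{-1}\Hsd\bm{e}=\zeros$. In case~2, it forces $\Hsd\bm{e}=\zeros$ and hence $\bm{e}=\zeros$. This settles case~2.

\emph{Case 3:} Suppose first that some $(\K',\S')\in\setK$ has $M(\K')=M^\circ$ and $\S'\ne\zeros$. Then $\Hz\S'\ne\zeros$ for almost every $\Hz$. This gives $\rdf=M^\circ=C$ for all large $t$.

Otherwise, the generalized Schur complement of $(\K_\circ)_{22}$ in $\K_\circ$ vanishes, so $\K_\circ$ has rank at most $\Nr$. Insert $\Om_\circ^{-1}=\id-\Om_\circ^{-1}\Hd\K_\circ\Hd^\he$ into~\eqref{eq:eig} and use~\eqref{eq:limit} to get
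\[
\Hd^\he\Hd\bar{\bm{e}}-\omega\bar{\bm{e}}=\bm{D}_\circ\K_\circ\Hd^\he\Hd\bar{\bm{e}}.
\]
The left side thus maps $\mathcal{V}$ linearly into a space of dimension at most $\Nr$. It vanishes only if $\Gsd\bm{e}=\omega\bm{e}$ and $\Hrd^\he\Hsd\bm{e}=\zeros$. For almost every $(\Hsd,\Hrd)$, the positive eigenvalues of $\Gsd$ are simple, and none of their eigenvectors satisfies the second equation. The map is then injective, and $\dim\mathcal{V}\le\Nr$.

By strict concavity of the log-determinant, all maximizers of $M$ give the same $\Om_\circ$. The eigenspace $\mathcal{V}$ is therefore determined by $(\Hsd,\Hrd)$ and does not depend on $\Hz$ or on the subsequence. Almost every $\Nr\times\Ns$ matrix $\Hz$ is injective on a fixed subspace of dimension at most $\Nr$.
\end{proof}

\section{Discussion}

We have shown that Gaussian PDF achieves capacity under the condition~\eqref{eq:criterion}, and Part~2 of Theorem~\ref{thm:scalar} shows that some condition is needed.

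\subsection{Comments on the Proof of Theorem~\ref{thm:main}}

The sum of the $\delta_i$ equals $I(\yr^n;\yd^n|m)$, the information about the relay noise that reaches the destination. For PDF it is negligible, since decoding removes the noise. By~\eqref{eq:mac}, each nat of this information costs one nat at the multiple-access cut. The coupling shows that it gains at most $\|\Gam\|^2/(1-\|\Gam\|^2)$ nats at the broadcast cut. The two cuts carry the weights $1-\lambda$ and $\lambda$, and~\eqref{eq:criterion} says that the weighted gain does not exceed the weighted cost. The extreme cases $\lambda=0$ and $\Gam=\zeros$ describe channels on which PDF meets the CSB.

For single antennas, we do not claim that~\eqref{eq:upper} is tighter than the bound of~\cite{EGN}, which starts from the same expansion. The new statement in that case is that the bound is attained.

\subsection{A Channel That Requires Partial Decoding}

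Theorem~\ref{thm:main} also covers channels on which DF is suboptimal. Let $\Hsr=\diag(2,\kappa)$ with $0\le\kappa^2\le\frac23$, $\Hsd=\id$, $\Hrd=\diag(1,0)$, $\PS=2$, and $\PR=1$. Write $\xs=(x_1,x_2)$ and $\xr=(x_3,x_4)$. Let $x_1,x_2,x_3$ have unit power, with correlation $\frac12$ between $x_1$ and $x_3$ and with $x_2$ independent of both. The choice $\Cv=\diag(0,1)$ then gives $\rpdf\ge\log8$.

Take $\lambda=\frac13$ and $\Gam=\diag(\frac12,\kappa)$, which satisfy~\eqref{eq:criterion}. Lemma~\ref{lem:G} with $\G=\diag(4,1)$ and Hadamard's inequality show that, on $\setK$,
\begin{align*}
\tfrac13B_{\Gam}(\S)+\tfrac23M(\K)
&\le\tfrac13\log(1+4S_{11})+\tfrac23\log(1+\E|x_1+x_3|^2)+\log(1+\E|x_2|^2)\\
&\le\log8+\tfrac13S_{11}+\tfrac16\E|x_1+x_3|^2+\tfrac12\E|x_2|^2-\tfrac54\ \le\ \log8 .
\end{align*}
The second step uses tangents at $4$, $4$, and $2$. The third uses $S_{11}\le\E|x_1-x_3/2|^2$ and the power constraints. Hence the capacity is exactly three bits.

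Equality above forces $\S=\diag(\frac34,1)$. For this $\S$, we have $\log|\id+\S\Gsr|<\log8$, so $\rdf<C$. Direct transmission achieves two bits. Finally, $B_{\zeros}(\S)>\log8$, so a slightly larger correlation shows that $\csb>C$.

\subsection{Generalizations}

The proofs of Theorems~\ref{thm:upper} and~\ref{thm:main} remain valid for any compact convex constraint on $\K$. They also apply to real-valued channels, with all rates halved.

As an application, consider single antennas with the sum power constraint $\tr\K\le P$. Let $\alpha,\beta,\gamma>0$ be the squared magnitudes of $H_{\mathrm{SR}},H_{\mathrm{SD}},H_{\mathrm{RD}}$, and suppose $\alpha^2\ge\beta(\alpha+\gamma)$. We have $M(\K)\le\log(1+(\beta+\gamma)P-\gamma S)$, with equality for coherent beamforming. The two terms in~\eqref{eq:df} meet at $S=(\beta+\gamma)P/(\alpha+\gamma)$, where their weighted sum is stationary for $\lambda=\gamma/(\alpha+\gamma)$. Corollary~\ref{cor:df} with $G=\alpha$ gives
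\[
C=\log\Bigl(1+\frac{\alpha(\beta+\gamma)}{\alpha+\gamma}P\Bigr).
\]
In this regime, the minimum energy per bit at unit noise variance is therefore $\frac{\alpha+\gamma}{\alpha(\beta+\gamma)}\log2$. This quantity was bounded in~\cite{EMZ}.

\subsection{Open Questions}

We do not know whether~\eqref{eq:criterion} is necessary for $C=\rpdf$. For single antennas, Theorem~\ref{thm:scalar} leaves the range $b+c<a<a^\star$ undecided, where $a^\star\le\frac32(b+c)$ is the value of $a>b+c$ that gives equality in~\eqref{eq:region}. This range is narrower than $1.8$~dB for all $b$ and $c$. Its lower end is not the true threshold, because the strict inequalities in the proof of Part~2 persist for $a$ slightly above $b+c$. Finding the threshold, and the capacity below it, remains open.

\end{document}
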